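\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\w}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\ez}{\mathbf e_z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\R}{\mathbb R}

\title[Axisymmetric Euler flows with measure vorticity]{Global existence of axisymmetric Euler flows with nonnegative vorticity for vortex filament and general measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the 3D Euler equations have a global weak solution, axisymmetric and without swirl, whenever the initial vorticity is a nonnegative measure with compact support away from the axis. The initial energy may be infinite. The vorticity remains a nonnegative measure, with constant circulation and impulse. The energy is finite and strictly decreasing for $t>0$, and it blows up at an integrable rate as $t\to0$. For a circular filament the energy can be prescribed, and the rate can be logarithmic. In particular, a dissipative flow issuing from a filament need not break the symmetry, a question raised by F. Gancedo, A. Hidalgo-Torn\'e and F. Mengual.
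\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem for the incompressible Euler equations in $\R^3$,
\begin{equation}\label{E}
\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=0,\qquad \operatorname{div}u=0,\qquad u(0)=u_0,
\end{equation}
for axisymmetric flows without swirl, $u=u^r(t,r,z)\mathbf e_r+u^z(t,r,z)\ez$. The vorticity of such a flow is azimuthal, and its component $\w=\partial_zu^r-\partial_ru^z$ obeys
\begin{equation}\label{V}
\partial_t\w+\partial_r(u^r\w)+\partial_z(u^z\w)=0\qquad\text{in }\Pi=\{(r,z):r>0\}.
\end{equation}
Equation \eqref{V} formally preserves the sign and the integral of $\w$, so finite nonnegative measures form a natural class of data. This class contains vortex sheets, which have finite energy, and circular vortex filaments, which do not. We ask whether such data give rise to weak solutions of \eqref{E} whose vorticity stays in the class.

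For planar flows with locally finite energy the answer is J.-M. Delort's theorem \cite{D91}. For axisymmetric flows, existence is known when $\w_0/r$ belongs to $L^1\cap L^p(\R^3)$ with $p>1$, see \cite{CK,JWY,JLN}, or to $L(\log L)^\alpha$ with $\alpha>1/2$, see \cite{CI}. These results rely on compactness, and the method meets an obstruction at measures. Delort showed in \cite{D92} that, for nonnegative axisymmetric sheets, the usual approximations either converge strongly or have a weak limit which is not a solution; see also \cite{JX}. Measure data can be treated once the equations are regularized, by viscosity \cite{FS} or in the Euler-$\alpha$ model \cite{JNTX}.

Convex integration offers another route. It gives axisymmetric solutions without swirl for certain data, with no control on the vorticity \cite{BW}. In the plane, S. Li \cite{Li} recently used the scheme of E. Bru\`e, M. Colombo and A. Kumar \cite{BCK} to treat sheets of either sign with locally finite energy. The work closest to ours is that of F. Gancedo, A. Hidalgo-Torn\'e and F. Mengual \cite{GHM}. Starting from one circular filament, they construct solutions for a short time, continuous in $L^p$ for $1<p<2$, with finite and decreasing energy for $t>0$ and with vorticity confined to a thin ring. They expect these solutions to lose the symmetry of the data, and they ask whether this loss is necessary. They also leave open whether the vorticity can be controlled in $L^1$.

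Our main result, Theorem \ref{thm2}, is that \emph{every} nonnegative measure with compact support in $\Pi$ is the initial vorticity of infinitely many global weak solutions of \eqref{E} which are axisymmetric, have no swirl, and whose vorticity is a nonnegative measure of constant mass. Their energy is finite and strictly decreasing for $t>0$. For the filament of unit radius and circulation, Theorem \ref{thm1} allows us to prescribe the energy. One may take $\|u(t)\|_{L^2}^2\sim\beta\log(1/t)$ with any $\beta>1$, and the vorticity stays in a thin ring moving at Kelvin's speed. So the properties listed above do not force a loss of symmetry. The particular rate found in \cite{GHM} is $\beta=1/2$, and we prove that it is impossible in our class. We also obtain finite energy data with nonnegative vorticity for which dissipative solutions in this class are not unique.

One limitation should be stated at once. The energy in Theorem \ref{thm2} behaves like $t^{-3/4}$ as $t\to0$, even if the initial energy is finite. For vortex sheets we thus obtain distributional solutions, square integrable in space and locally in time, but not solutions of bounded energy as in \cite{D91}.

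We start from the idea used by A. Bronzi, M. Lopes Filho and H. Nussenzveig Lopes \cite{BLN} for helical flows. They carry the symmetrized vorticity formulation of Delort and S. Schochet \cite{S95} over to a three-dimensional symmetry class by means of an explicit Green's function. The leading singularity of the Biot-Savart kernel cancels, and a weaker, unbounded term remains, which they control by an $L^p$ bound. In the axisymmetric case the remaining term is a vertical flux of vorticity, proportional to the energy density. This is Delort's obstruction, and we use it as a control: a tight cluster of rings rises at a speed determined by the energy stored in it. The rings in a cluster are themselves clusters, whose speeds regulate that energy, and so on indefinitely. The energies of successive generations decay geometrically, which yields an exact solution.

Tuning the speed of a concentrated vortex through its size is an idea found, for dipoles, in \cite{BCK}. Our feedback is the damping feedback of Jurdjevic and Quinn \cite{JQ}. Point vortex approximation of measure vorticity goes back to \cite{S96}. Bursts of planar point vortices were constructed in \cite{GP}, and their controllability is studied in \cite{DG}.

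Section \ref{sec:pre} contains notation and two lemmas on planar point vortices. In Section \ref{sec:vort} we symmetrize the vorticity equation, define weak solutions and build the approximate solutions. Section \ref{sec:fil} treats the filament and Section \ref{sec:gen} treats general data.

\section{Preliminaries}\label{sec:pre}

Points of $\Pi$ are written $x=(r,z)$ and $x'=(r',z')$. We set $\ez=(0,1)$ and $(v_1,v_2)^\perp=(-v_2,v_1)$. By the scaling $u\mapsto cu(ct,\cdot)$ we may assume that $\w_0$ is a probability measure. Each construction takes place in a strip $S=\{r_-\le r\le r_+\}$, $r_->0$, and involves an integer $q\ge5$. Constants may depend on $S$ and $q$. Statements about derivatives of Lipschitz functions hold almost everywhere.

Let $Y$ be the set of $y=(y_1,\dots,y_q)$ with distinct $y_i=(\xi_i,\eta_i)\in\R^2$ and $\sum y_i=0$. Write $y_{ij}=y_i-y_j=(\xi_{ij},\eta_{ij})$ and define
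\begin{gather*}
W_i(y)=-\sum_{j\ne i}\frac{y_{ij}^\perp}{|y_{ij}|^2},\qquad
\Phi(y)=\frac12|y|^2-\sum_{i<j}\log|y_{ij}|,\\
D_i(y)=\frac{\partial\Phi}{\partial\eta_i}=\eta_i-\sum_{j\neq i}\frac{\eta_{ij}}{|y_{ij}|^2}.
\end{gather*}
The point vortex system $y'=W(y)$ conserves $|y|$ and $\Phi$. The sublevel sets of $\Phi$ are compact in $Y$. Also $\sum W_i=0$ and $\sum D_i=0$ on $Y$.

\begin{lemma}\label{obs}
There is $\Phi_*$ such that no solution of $y'=W(y)$ with $\Phi(y)\ge\Phi_*$ satisfies $D(y(s))=0$ for all $s\in[0,1]$.
\end{lemma}

\begin{proof}
Suppose that $D(y)=0$ on $[0,1]$. We bound $|y|$ from above and the $|y_{ij}(0)|$ from below, which bounds $\Phi$. Every solution of the point vortex system satisfies
\begin{equation}\label{vir}
\sum_i\eta_i\xi_i'=\sum_{i<j}\eta_{ij}^2/|y_{ij}|^2.
\end{equation}
Here $\xi_i'=\eta_i$, so $|\xi_i'|=|\eta_i|\le q$. If $|y|$ is large, the indices therefore split into two nonempty sets $I,J$ with $\xi_{ij}\ge c|y|$ on $[0,1]$ for $i\in I$, $j\in J$. The function $f=\sum_I\eta_i=\sum_I\xi_i'$ satisfies
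\[
f=\sum_{I\times J}\frac{\eta_{ij}}{|y_{ij}|^2}=O(|y|^{-2}),\qquad f'=-\sum_{I\times J}\frac{\xi_{ij}}{|y_{ij}|^2}\le-\frac c{|y|}.
\]
Hence $|y|\le C$.

Suppose next that, along a sequence of such solutions, the smallest initial distance $\mu=|y_{12}(0)|$ tends to zero. The points $(y_i(\mu^2s)-y_1(0))/\mu$ solve the same system, and they stay at mutual distance at least $1/2$ on a fixed time interval. Along a subsequence, those which remain bounded converge to a solution with at least two vortices. Their horizontal velocities are $\mu\eta_i\to0$. By \eqref{vir} the limit vortices lie on one horizontal line at each time. This is impossible, because the rightmost one then descends and the leftmost one rises.
\end{proof}

Fix $\Phi_0\ge\Phi_*$ such that $\Phi\le\Phi_0$ on $Y_0=\{y\in Y:|y_i|\le2q,\ |y_{ij}|\ge1/2\}$. The next lemma says that a weak vertical feedback traps the configuration.

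\begin{lemma}\label{trap}
There is $\delta>0$ with the following property. Let $y$ be a Lipschitz curve in $\{\Phi\le\Phi_0+1\}$ with $\Phi(y(0))\le\Phi_0$, and let
\begin{equation}\label{fb}
y_i'=W_i(y)-\alpha D_i(y)\ez+f_i,\qquad 0<\alpha\le\delta,\quad|\alpha'|\le\alpha,\quad|f|\le\delta\alpha,
\end{equation}
with $\alpha$ Lipschitz. Then $\Phi(y)<\Phi_0+1/2$ at all times.
\end{lemma}

\begin{proof}
By Lemma \ref{obs} and compactness, $\int_0^1|D|^2ds\ge c>0$ along every point vortex orbit in $\{\Phi=\Phi_0\}$. Along $y$ we have $\Phi'=-\alpha|D|^2+O(\delta\alpha)$. Suppose that $\Phi$ reaches $\Phi_0+1/2$ at time $s_1$, and let $s_0<s_1$ be the last time at which $\Phi=\Phi_0$. As $|\Phi'|\le C\delta$, we have $s_1>s_0+1$. On $[s_0,s_0+1]$ the curve is within $C\delta$ of the orbit through $y(s_0)$, and $\alpha$ varies at most by a factor $e$. Hence $\Phi(y(s_0+1))-\Phi_0\le\alpha(s_0)(-c/e+C\delta)<0$, contrary to the choice of $s_0$.
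\end{proof}

\section{Vorticity formulation}\label{sec:vort}

\subsection{Biot-Savart law}

The velocity induced by a measure $\w$ is $(u^r,u^z)=\int K(\cdot,x')\,d\w(x')$, where $K=r^{-1}(\nabla_xG)^\perp$ and
\[
G(x,x')=\frac{\sqrt{rr'}}{2\pi}F\Big(\frac{|x-x'|^2}{rr'}\Big),\qquad F(s)=\int_0^\pi\frac{\cos\varphi\,d\varphi}{\sqrt{2(1-\cos\varphi)+s}}>0.
\]
Near $s=0$ one has $F(s)=F_0(s)\log(1/s)+F_1(s)$, with $F_0,F_1$ analytic and $F_0(0)=1/2$. For large $s$ one has $|F^{(m)}(s)|\le C_ms^{-m-3/2}$. See \cite[Section 2]{FS}.

\begin{lemma}\label{kernel}
On $S\times S$ we have $G+|\nabla G|\le C|x-x'|^{-p}$ for $1\le p\le3$, and $|\nabla^mG|\le C|x-x'|^{-m}$ for $m=2,3$. Moreover,
\begin{align}
G(x,x')&=\frac r{2\pi}\log\frac1{|x-x'|}+O(1)\qquad\text{if }|x-x'|\le1,\label{G}\\
K(x,x')&=-\frac{(x-x')^\perp}{2\pi|x-x'|^2}+\frac{G(x,x')}{2r^2}\ez+O(1).\label{K}
\end{align}
\end{lemma}

\begin{proof}
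The bounds and \eqref{G} follow directly from the properties of $F$. With $s=|x-x'|^2/(rr')$, differentiation gives
\[
K=\frac G{2r^2}\ez+\frac{\sqrt{rr'}}{2\pi r}\,sF'(s)\Big(\frac{2(x-x')^\perp}{|x-x'|^2}-\frac{\ez}r\Big).
\]
Since $sF'(s)=-\frac12+O(s\log\frac1s)$, we obtain \eqref{K} near the diagonal. Away from the diagonal all its terms are bounded.
\end{proof}

\subsection{Weak solution}

For $\phi\in C^2(\Pi)$ we symmetrize as in \cite{BLN,S95}:
\[
\cH_\phi(x,x')=\tfrac12\big(K(x,x')\cdot\nabla\phi(x)+K(x',x)\cdot\nabla\phi(x')\big).
\]
By \eqref{K},
\begin{equation}\label{H}
\begin{split}
\cH_\phi={}&-\frac{(x-x')^\perp\cdot(\nabla\phi(x)-\nabla\phi(x'))}{4\pi|x-x'|^2}+\frac G4\Big(\frac{\partial_z\phi(x)}{r^2}+\frac{\partial_z\phi(x')}{r'^2}\Big)\\
&+O\big(|\nabla\phi(x)|+|\nabla\phi(x')|\big).
\end{split}
\end{equation}
Only the second term is unbounded, and it is controlled by the energy $\cE(\w)=\iint G\,d\w\,d\w$.

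\begin{definition}\label{ws}
A weak solution of \eqref{V} with initial vorticity $\w_0$ is a weakly continuous family of probability measures $\w(t)$, $t\ge0$, such that
\begin{itemize}
\item[(i)] for bounded $t$ the supports lie in a compact subset of $\Pi$;
\item[(ii)] $\cE(\w(\cdot))\in L^1_{loc}([0,\infty))$;
\item[(iii)] for all $\phi\in C^2(\Pi)$ and $t\ge0$,
\[
\int\phi\,d\w(t)-\int\phi\,d\w_0=\int_0^t\iint\cH_\phi\,d\w(\tau)\,d\w(\tau)\,d\tau.
\]
\end{itemize}
\end{definition}

Since $\cH_{r^2}=0$, weak solutions conserve the impulse $\int r^2d\w$.

\begin{prop}\label{vel}
The velocity of a weak solution belongs to $C([0,\infty);L^p(\R^3))$ for $1<p<2$, and $\|u(t)\|_{L^2}^2=2\pi\cE(\w(t))$ whenever the latter is finite. It solves \eqref{E}: for every divergence free $\Psi\in C_c^\infty([0,\infty)\times\R^3;\R^3)$,
\[
\int_0^\infty\!\!\int_{\R^3}\big(u\cdot\partial_t\Psi+u\otimes u:\nabla\Psi\big)+\int_{\R^3}u_0\cdot\Psi(0)=0.
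\]
\end{prop}

\begin{proof}
The velocity induced by $\delta_x$ lies in $L^p(\R^3)$. It depends continuously on $x$, being obtained from one fixed field by translation and dilation. This gives the first claim.

It suffices to derive the time-integrated form of the equation for $\Psi$ independent of $t$. Averaging over rotations about the axis and reflections in meridian planes, we may assume that $\Psi$ is axisymmetric without swirl. Then $(\Psi^r,\Psi^z)=r^{-1}(\nabla\phi)^\perp$, where $\phi=\int_0^r\varrho\,\Psi^z(\varrho,z)\,d\varrho$ has bounded support. For smooth $\w$, integration by parts gives
\[
\int|u|^2=2\pi\cE(\w),\quad\int u\cdot\Psi=2\pi\!\int\phi\,d\w,\quad\int u\otimes u:\nabla\Psi=2\pi\!\iint\cH_\phi\,d\w\,d\w.
\]
If $\w\ge0$ has finite energy, let $\w^\kappa$ be its radial mollification in $\Pi$. Radial averaging does not increase $\log(1/|x|)$, and the diagonal is $\w\otimes\w$-null. By \eqref{G}, \eqref{H} and dominated convergence, $\iint f\,d\w^\kappa d\w^{\kappa'}\to\iint f\,d\w\,d\w$ as $\kappa,\kappa'\to0$, for $f=G$ and $f=\cH_\phi$. So the velocities converge in $L^2$ and the three identities persist. Now use (iii).
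\end{proof}

\subsection{Approximate solutions}

We consider $q^n$ rings $x_i(t)=(r_i,z_i)\in S$, each of circulation $\gamma_i=q^{-n}$, moving by
\begin{equation}\label{ode}
\dot x_i=\sum_{j\ne i}\gamma_jK(x_i,x_j)+\frac{E_i}{2\gamma_ir_i^2}\ez.
\end{equation}
The numbers $E_i\ge0$ are controls. They stand for the energy of an unresolved core. This system conserves $\sum\gamma_ir_i^2$.

A \emph{cluster} $a$ is a set of rings. Let $\w_a=\sum_{i\in a}\gamma_i\delta_{x_i}$, with mass $\gamma_a$ and barycenter $X_a=(R_a,Z_a)$. The energy of $a$, and the velocity induced by the other rings, are
\[
E_a=\sum_{i\in a}E_i+\sum_{i,j\in a,\ i\ne j}\gamma_i\gamma_jG(x_i,x_j),\qquad u_a=\sum_{j\notin a}\gamma_jK(\cdot,x_j).
\]
With $\|\cdot\|$ the supremum over the convex hull of $a$, put
\[
M_a=\|u_a\|+\|\nabla u_a\|,\qquad v_a=\|u_a\|+E_a/\gamma_a+\gamma_a.
\]

\begin{lemma}\label{cluster}
There are weights $m_i\ge0$, with $\sum_{i\in a}m_i=E_a$, such that
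\begin{equation}\label{id}
\frac d{dt}\int\phi\,d\w_a=\int u_a\cdot\nabla\phi\,d\w_a+\sum_{i\in a}m_i\frac{\partial_z\phi(x_i)}{2r_i^2}+O\big(\gamma_a^2(\|\nabla\phi\|+\|\nabla^2\phi\|)\big).
\end{equation}
In particular $|\dot R_a|\le\|u_a\|+C\gamma_a$ and
\begin{equation}\label{center}
\dot X_a=\frac1{\gamma_a}\int u_a\,d\w_a+\frac{E_a}{2\gamma_aR_a^2}\ez+O\Big(\gamma_a+\frac{E_a}{\gamma_a}\operatorname{diam}a\Big).
\end{equation}
If $f$ is $C^2$ on the product of the convex hulls of $a$ and $b$, then, with suprema over this product,
\begin{equation}\label{two}
\Big|\frac d{dt}\iint f\,d\w_a\,d\w_b\Big|\le C\gamma_a\gamma_b\big((v_a+v_b)\|\nabla f\|+(\gamma_a+\gamma_b)\|\nabla^2f\|\big).
\end{equation}
\end{lemma}

\begin{proof}
The interactions within $a$ contribute $\sum_{i\ne j}\gamma_i\gamma_j\cH_\phi(x_i,x_j)$ to the derivative. So \eqref{H} gives \eqref{id}, with $m_i=E_i+\sum_{j\in a\setminus\{i\}}\gamma_i\gamma_jG(x_i,x_j)$. Take $\phi=r$ and $\phi=z$ for the next two claims. For \eqref{two}, apply \eqref{id} in each variable.
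\end{proof}

These estimates do not depend on the distances between the rings of a cluster. This is what symmetrization gains for us.

\begin{prop}\label{limit}
Let $E$ be continuous on $(0,\infty)$ and integrable near $0$. Let $\w^n=\sum\gamma_i\delta_{x_i}$ solve \eqref{ode} on $[t_n,\infty)$, with total energy $E(t)$. Assume that $t_n\to0$, that $\w^n(t_n)\rightharpoonup\w_0$, and that the supports are uniformly bounded for bounded $t$. Assume also:
\begin{itemize}
\item[(N)] for all $t,\kappa>0$ there is $\varrho>0$ such that, for large $n$, the rings at time $t$ can be partitioned into clusters at mutual distance at least $\varrho$, with $\sum_aE_a\le\kappa$.
\end{itemize}
Then a subsequence converges weakly, for every $t$, to a weak solution with $\cE(\w(t))=E(t)$ for $t>0$. Its velocity belongs to $C((0,\infty);L^2)$.
\end{prop}

\begin{proof}
Extend $\w^n$ as a constant to $[0,t_n]$. By \eqref{id}, $|\frac d{dt}\int\phi\,d\w^n|\le C_\phi(1+E(t))$, so the Arzel\`a-Ascoli theorem gives a limit $\w$. Fix $t>0$. By (N), $\sum_iE_i\to0$, and for every $m>0$
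\[
\iint_{|x-x'|<\varrho}\min(G,m)\,d\w^nd\w^n\le\kappa+mq^{-n}.
\]
Hence $\iint_{|x-x'|<\varrho}G\,d\w\,d\w\le\kappa$. Let $f=G$ or $f=\cH_\phi$. Then $f$ is continuous off the diagonal, and $|f|\le CG$ near it. Cutting off a neighborhood of the diagonal, we find
\[
\sum_{i\ne j}\gamma_i\gamma_jf(x_i,x_j)\longrightarrow\iint f\,d\w\,d\w.
\]
The choice $f=G$ gives $\cE(\w(t))=E(t)$. The choice $f=\cH_\phi$, with dominated convergence in time, gives (iii). Finally, $u$ is continuous in $L^p$ and its $L^2$ norm is continuous for $t>0$, so it is continuous in $L^2$ there.
\end{proof}

\subsection{Nested clusters}

A single ring is a \emph{tree} of level $n$. A tree $a$ of level $k<n$ is a union of $q$ trees of level $k+1$, its children, so that $\gamma_a=q^{-k}$. A \emph{root} is a tree which is not a child. For a large constant $\Lambda$ set
\[
\theta=\frac{q-4}{q-1},\qquad A_k=3^{k+1}\Lambda,\qquad L_a=\frac{2\pi E_a}{\gamma_a^2R_a}.
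\]
Each tree has a \emph{scale} $\ve_a$. Unless stated otherwise this is the \emph{natural scale} $e^{-\theta L_a}$, and only roots may have another one. The shape $y^a\in Y$ and the interaction energy of the children $b$ of $a$ are
\[
y^a_b=\frac{X_b-X_a}{\ve_a},\qquad\cG_a=\sum_{b\ne b'}\iint G\,d\w_b\,d\w_{b'}.
\]
We shall prescribe the energies of the roots, and pass them down by the rule
\begin{equation}\label{rule}
E_b=\frac{E_a-\cG_a}q-A_k\gamma_b^2D_b(y^a).
\end{equation}
This is consistent with the definition of $E_a$, because $\sum D_b=0$. It determines the controls $E_i$ as locally Lipschitz functions of time and of the positions.

A tree is \emph{regular} if $\Phi(y^c)\le\Phi_0+1$ and $L_b\ge3L_c$ for every tree $c$ contained in it, itself included, and every child $b$ of $c$. We impose two conditions on a tree of level $k$:
\begin{gather}
L_a\ge\Lambda A_k,\qquad M_a+|\dot L_a|\le\gamma_ae^{\theta L_a},\label{H1}\\
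e^{-\theta L_a}\le\ve_a\le\frac1{\Lambda A_k},\qquad L_a\ve_a+\frac{M_a\ve_a+|\dot\ve_a|}{\gamma_a}\le\frac{A_k}\Lambda.\label{H2}
\end{gather}
At the natural scale, \eqref{H1} implies \eqref{H2} when $\Lambda$ is large.

\begin{prop}\label{tree}
There is $\Lambda$, depending only on $q$ and $S$, such that the following holds. Let $a$ be a tree of level $k<n$ which is regular and satisfies \eqref{H1} and \eqref{H2} on a time interval. Then:
\begin{itemize}
\item[(i)] $\operatorname{diam}a\le C\ve_a$, the children are at mutual distance at least $\ve_a/C$, and $\frac72L_a\le L_b\le(q+1)L_a$. At the natural scale, $\sum_bE_b\le\frac9{10}E_a$.
\item[(ii)] After a change of time, $y^a$ satisfies \eqref{fb}.
\item[(iii)] Every child satisfies \eqref{H1}, and hence \eqref{H2}.
\end{itemize}
\end{prop}

\begin{proof}
We drop the index $a$ from $\gamma,\ve,L,y$, and write $A=A_k$ and $\Theta=e^{\theta L}\ge1/\ve\geq\Lambda A$. Constants in this proof do not depend on $\Lambda$.

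(i) By regularity all the energies are positive and $\ve_b\le\Theta^{-3}\le\ve^3$, and likewise in each later generation. This gives the geometric assertions. By \eqref{G},
\[
\cG_a=q(q-1)\gamma_b^2\frac{R_a}{2\pi}\Big(\log\frac1\ve+O(1)\Big),
\]
so \eqref{rule} becomes
\begin{equation}\label{static}
L_b=\frac{R_a}{R_b}\Big(qL-(q-1)\log\frac1\ve+O(A)\Big).
\end{equation}
Here $R_a/R_b=1+O(1/\Lambda)$, $A\le L/\Lambda$ and $0\le(q-1)\log(1/\ve)\le(q-4)L$. The bounds on $L_b$ follow. At the natural scale $L_b=(4+O(1/\Lambda))L$, whence $\sum E_b=(4+O(1/\Lambda))E_a/q$.

(ii) Apply \eqref{center} to a child $b$. Its error term is $O(\gamma)$, since $L_b\ve_b\le1$. Next,
\[
\frac1{\gamma_b}\int u_b\,d\w_b=u_a(X_a)+\gamma_b\sum_{b'\ne b}K(X_b,X_{b'})+O(M_a\ve+\gamma).
\]
By \eqref{G}, the middle term of \eqref{K} is the same for all pairs of children, up to $O(1)$. Replacing $R_b$ by $R_a$ in $E_b/(2\gamma_bR_b^2)$ costs $O(\gamma L\ve)$. We insert \eqref{rule} and subtract the average over $b$, which removes all the common terms. Using \eqref{H2}, we get
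\begin{equation}\label{shape}
\ve\dot y_b=\frac{\gamma_b}{2\pi\ve}W_b(y)-\frac{A\gamma_b}{2R_a^2}D_b(y)\ez+O\Big(\frac{A\gamma}\Lambda\Big).
\end{equation}
With $ds=\gamma_b\,dt/(2\pi\ve^2)$ this is \eqref{fb}, where $\alpha=\pi A\ve/R_a^2\le C/\Lambda$ and $|f|\le C\alpha/\Lambda$. Finally,
\[
|\alpha'|/\alpha\le C\gamma^{-1}\ve\big(|\dot\ve|+\ve M_a+\ve\gamma\big)\le CA\ve/\Lambda\le1.
\]

(iii) First, $L_b\ge3L\ge\Lambda A_{k+1}$. By (i), \eqref{H1} and Lemma \ref{kernel}, $v_b\le C\gamma\Theta$ and $M_b\le C\gamma\Theta^2$. Then \eqref{center}, \eqref{two} and \eqref{shape} give
\[
|\dot X_b|\le C\gamma\Theta,\qquad|\dot\cG_a|\le C\gamma^3\Theta^2,\qquad|\dot y|\le C\gamma\Theta^2.
\]
Differentiating \eqref{rule}, and using $L\le\Theta$, we obtain
\[
M_b+|\dot L_b|\le CA\gamma\Theta^2\le\gamma_b\Theta^3\le\gamma_be^{\theta L_b}.\qedhere
\]
\end{proof}

\begin{cor}\label{cont}
Suppose that the energies and scales are locally Lipschitz in time, and that each tree is regular, with $\Phi(y^a)\le\Phi_0$, when it is formed. Then the solution of \eqref{ode} continues, and all trees remain regular, as long as the roots stay apart, stay in the interior of $S$, and satisfy \eqref{H1} and \eqref{H2}.
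\end{cor}

\begin{proof}
While the roots are regular, (iii) shows that Proposition \ref{tree} applies to every tree. By (i), (ii) and Lemma \ref{trap}, both inequalities in the definition of regularity are then strict. By (i) the rings do not collide. We conclude by continuity.
\end{proof}

\section{First existence theorem: circular filament}\label{sec:fil}

For a filament one root is enough. By scaling we take $\w_0=\delta_{(1,0)}$.

\begin{theorem}\label{thm1}
For each $\sigma\in(0,1)$ there is $\cL_*$ with the following property. Let $\cL:(0,\infty)\to[\cL_*,\infty)$ be locally Lipschitz and integrable near $0$, with $|\cL'|\le e^{\sigma\cL}$ and $\cL(t)\to\infty$ as $t\to0$. Then there is a weak solution with initial vorticity $\delta_{(1,0)}$ such that, for all $t>0$,
\[
\|u(t)\|_{L^2}^2=\cL(t),\qquad\operatorname{supp}\w(t)\subset\{|x-(1,Z(t))|\le e^{-\sigma\cL(t)}\},
\]
where $Z(0)=0$ and $|Z'-\cL/4\pi|\le C$.
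\end{theorem}

For $\beta>1$, the decreasing profile $\cL(t)=\cL_0+\beta\log(1+1/t)$ is allowed, with $\sigma=1/\beta$ and $\cL_0$ large.

\begin{proof}
Take $S=\{1/2\le r\le2\}$ and $q$ so large that $\theta>\sigma$. Fix $\sigma'\in(\sigma,\theta)$. Let the $q^n$ rings form one root $a$ of level $0$. For $t\ge t_n=1/n$ prescribe $E_a=\cL/2\pi$, that is, $L_a=\cL/R_a$.

We first find a regular configuration at time $t_n$. Fix $y^*\in Y_0$, $X_a=(1,0)$ and $\tilde L_a=\cL(t_n)$. Given a number $\mu_b\in[3,5]$ for each tree $b\ne a$, define recursively, for each child $b$ of a tree $c$,
\[
\tilde L_b=\mu_b\tilde L_c,\qquad X_b=X_c+e^{-\theta\tilde L_c}y_b^*.
\]
This places the rings, and the $X_b$ are the barycenters. Apply \eqref{rule} to $c$ with $\tilde L_c$ in place of $L_c$, and write the resulting $L_b$ as $\mu_b'\tilde L_c$. The computation leading to \eqref{static} gives $\mu_b'=4+O(1/\Lambda)$. By Brouwer's theorem the map $\mu\mapsto\mu'$ has a fixed point. There $L_b=\tilde L_b$ for all $b$, and all the shapes equal $y^*$.

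We have $M_a=0$ and $|\dot R_a|\le C$. While $|R_a-1|\le\min(1/4,\theta/\sigma'-1)$, it follows for large $\cL_*$ that
\[
|\dot L_a|\le C(e^{\sigma\cL}+\cL)\le e^{\sigma'\cL}\le e^{\theta L_a},
\]
so \eqref{H1} holds. Conservation of $\sum\gamma_ir_i^2$ gives $|R_a(t)-1|\le C(e^{-\sigma'\cL(t)}+e^{-\sigma'\cL(t_n)})$. Hence the condition on $R_a$ persists, and the solution is global by Corollary \ref{cont}. By \eqref{center}, $\dot Z_a=\cL/(4\pi R_a^2)+O(1)$.

By Proposition \ref{tree}(i), the trees of level $j$ have total energy at most $(9/10)^jE_a$, and their mutual distances are at least $C^{-1}\exp(-(q+1)^jL_a)$. This is (N). Proposition \ref{limit} gives the solution, and the bounds on $R_a$, $\dot Z_a$ and $\operatorname{diam}a$ pass to the limit.
\end{proof}

The support of $\w(t)$ is covered by $q^j$ discs of radius $Ce^{-c3^j}$ for every $j$. It therefore has Hausdorff dimension zero, although the energy is finite.

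\begin{cor}\label{nonuniq}
There is a probability measure of finite energy which is the initial vorticity of a weak solution with constant energy, and of uncountably many weak solutions with strictly decreasing energy. All their velocities belong to $C([0,\infty);L^2)$.
\end{cor}

\begin{proof}
Fix an admissible $\cL$ on $(0,1]$ with $\cL(1)>\cL_*$. The approximate solutions up to time $1$ do not depend on the continuation of $\cL$. Fix a subsequence along which they converge at time $1$, and extract a further subsequence for each constant or decreasing admissible continuation. The solutions so obtained share the value $\w(1)$, which we take as the initial vorticity.
\end{proof}

The solutions of \cite{GHM} satisfy $\|u(t)\|_{L^2}^2=\frac12\log(1/t)+O(1)$. This rate cannot occur in our class.

\begin{prop}\label{lower}
Every weak solution in the sense of Definition \ref{ws} with initial vorticity $\delta_{(1,0)}$ satisfies
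\[
\liminf_{t\to0}\frac1{t\log(1/t)}\int_0^t\|u(\tau)\|_{L^2}^2\,d\tau\ge\frac34.
\]
\end{prop}

\begin{proof}
Let $g(x)=|x|^2/(1+|x|^2)$, so that $\nabla g=m(|x|)x$ with $m(\varrho)=2(1+\varrho^2)^{-2}$. For $|x'|\le|x|$ the mean value theorem gives
\[
\frac{|(x-x')^\perp\cdot(\nabla g(x)-\nabla g(x'))|}{|x-x'|^2}\le|x'|\,\frac{|m(|x|)-m(|x'|)|}{|x-x'|}\le8g(x).
\]
Fix a small $t$. We may assume that $\int_0^t\|u\|_{L^2}^2\le t\log(1/t)$. Let $\phi(x)=g((x-(1,0))/\sqrt t)$ and $I(\tau)=\int\phi\,d\w(\tau)$. By \eqref{H},
\[
I'\le CI/t+Ct^{-1/2}(1+\cE(\w)),\qquad I(0)=0.
\]
Hence $I\le Ct^{1/2}\log(1/t)$ on $[0,t]$. By Chebyshev's inequality, all but $C/\log(1/t)$ of the mass lies within $t^{3/4}\log(1/t)$ of $(1,0)$. Then \eqref{G} gives $2\pi\cE(\w(\tau))\ge(\frac34-o(1))\log(1/t)$ for all $\tau\le t$.
\end{proof}

\section{Second existence theorem: general case}\label{sec:gen}

For general data we begin with every ring as a separate root. To obtain (N), we unite the roots into larger ones on a schedule independent of $n$. The only controls are the vertical speeds of the roots. We use them to keep the roots at distinct heights, and to bring together roots of nearly equal radius. The few roots that find no partners are parked above the others.

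\begin{theorem}\label{thm2}
Let $\w_0$ be a probability measure with compact support in $\Pi$. For every sufficiently large $B$ there is a weak solution with initial vorticity $\w_0$ and
\[
\cE(\w(t))=B+t^{-3/4}\qquad\text{for all }t>0.
\]
Its velocity solves \eqref{E} and belongs to
\[
L^2_{loc}([0,\infty);L^2)\cap C((0,\infty);L^2)\cap C([0,\infty);L^p),\qquad1<p<2.
\]
\end{theorem}

\begin{proof}
After a translation, $\operatorname{supp}\w_0$ lies in the interior of a strip $S$ and in $\{1\le z\le\zeta_*-3\}$. Constants may now depend on $\zeta_*$ and $\Lambda$, but not on $n$, $k$ or $B$. Set
\[
q=5,\qquad N_k=5^k,\qquad\nu_k=N_k^{1/200},\qquad t_k=\nu_k^{-8},\qquad E(t)=B+t^{-3/4},
\]
and define $k_0$ by $\nu_{k_0-1}^6<B\le\nu_{k_0}^6$. For $k=n,\dots,k_0+1$, \emph{stage $k$} is the interval $[t_k,t_{k-1}]$. Within it we write $N=N_k$, $\nu=\nu_k$ and
\[
h=\nu^{-4},\qquad d=d_k=\frac h{8N},\qquad\lambda=\frac{\nu^8}N,\qquad\rho=\frac{\nu^{-9/2}}{N^2}.
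\]
Note that $E(t)\asymp\nu^6$ in stage $k$, and that $\nu$ is large because $B$ is.

\smallskip
\emph{Step 1. The energies of the roots.} For a root $a$ put
\[
P_a=\int2r^2d\w_a,\qquad\bar u_a=\frac1{P_a}\int2r^2u_a\cdot\ez\,d\w_a,\qquad U_a=\sum_{a'\ne a}\frac{\gamma_{a'}}{|X_a-X_{a'}|},
\]
where the sum is over roots. Let $[\bar u_a]$ be the truncation of $\bar u_a$ to $[-E^{5/6},E^{5/6}]$. Given speeds $w_a(t)\ge0$, we prescribe
\begin{equation}\label{law}
E_a=P_a\big(V+w_a-[\bar u_a]\big).
\end{equation}
The common speed $V$ is chosen so that the total energy is $E(t)$:
\begin{equation}\label{defV}
V\sum_aP_a=E-\sum_{a\ne a'}\iint G\,d\w_a\,d\w_{a'}-\sum_aP_a\big(w_a-[\bar u_a]\big).
\end{equation}
The \emph{height} of $a$ is $\zeta_a=Z_a-\int_{t_n}^tV$. Unless stated otherwise $w_a=0$. Every change of $w_a$ is made linearly over a time $N^{-10}$.

In Steps 2--5 we assume that the roots are regular and that $V\asymp E$. Step 6 closes this continuity argument. By \eqref{law}, a root of level $j$ has $L_a\ge N_j$, so its natural scale is at most $e^{-\theta N_j}$. The roots will always be much farther apart than their diameters. Lemmas \ref{kernel} and \ref{cluster} then give
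\begin{equation}\label{motion}
\begin{gathered}
\dot\zeta_a=w_a+\bar u_a-[\bar u_a]+O\big(\gamma_a+\ve_a(U_a+w_a+E)\big),\\
|\dot R_a|+|\bar u_a|\le C(U_a+\gamma_a).
\end{gathered}
\end{equation}
At the natural scale the error in the first line will be $O(\gamma_a)$, since $U_a+w_a+E$ will be bounded by a power of $N_j$.

\smallskip
\emph{Step 2. The state at the start of a stage.} At time $t_k$ all roots have their natural scale, and they are of two kinds.
\begin{itemize}
\item \emph{Free} roots have level $k$. Their heights lie in $[0,\zeta_*-2]$ and differ pairwise by at least $d_k/20$.
\item \emph{Parked} roots have levels $j>k$. There are at most $CN_j\nu_j^{-4}$ of level $j$, and the $i$-th of these has height $\zeta_*-1/j+i\nu_j^2/N_j+O(1/N_j)$.
\end{itemize}
To arrange this at time $t_n$, approximate $\w_0$ weakly by $5^n$ equal atoms in its support. Number them by height and raise the $i$-th by $id_n$.

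We call all roots that are not parked at time $t_k$ free until the stage ends. During the stage their heights will differ pairwise by at least $d/30$, except for at most one root, the \emph{traveller}. Those above $\zeta_*-2$ will have total mass $O(\nu^{-4})$ and will stay below $\zeta_*-1/k+C\nu^{-2}$.

The parked roots of level $j$ have total mass $O(\nu_j^{-4})$, and they are at distance at least $c/j^2$ from all other roots. Summing harmonic series, we find
\begin{equation}\label{U}
U_a\le C\quad(a\text{ parked}),\qquad U_a\le C\nu^4\log N\quad(a\text{ free}).
\end{equation}
In the second bound we omit the term due to the traveller. For the traveller itself we omit the term due to the root nearest in height. Since $E^{5/6}\ge c\nu^5$, the truncation can be activated only by these omitted terms. In particular parked roots satisfy $\dot\zeta_a=O(\gamma_a)$ and $\dot R_a=O(1)$, so they keep their places until time $t_{k_0}$.

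\smallskip
\emph{Step 3. Moving one root.} A \emph{trip} takes a free root $a$, of level $k$ or $k-1$ and of natural scale, up to a target height. The other free roots have $w_b=0$. Their heights differ by at least $d/2$ from each other, from the starting height and from the target. Those that $a$ passes have their natural scale.

We set $w_a=N\nu^5$ until the target is reached, with one exception. When the distance from $a$ to a root $b$ drops to $\rho$, we set $w_a=0$, wait until $X_a$ is vertically above $X_b$, and then resume. By \eqref{center}, \eqref{K} and \eqref{U}, during a wait
\[
\dot X_a-\dot X_b=-\frac{\gamma_a+\gamma_b}{2\pi}\frac{(X_a-X_b)^\perp}{|X_a-X_b|^2}+O(\nu^6).
\]
The first term is a rotation with period comparable to $N\rho^2$, and $\nu^6N\rho^2\ll\rho$. So a wait lasts at most $CN\rho^2$, the distance stays close to $\rho$, and both roots move by $O(\rho)$. Between waits the induced velocities are at most $C/(N\rho)=CN\nu^{9/2}$. Hence $a$ rises relative to every other root at speed at least $N\nu^5/2$, apart from the switching times, in which it moves by less than $N^{-8}$. In particular it waits at most once for each root.

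A trip of length $\ell$ therefore takes time at most $C(\ell+h)/(N\nu^5)$. For each other free root $b$,
\begin{equation}\label{kick}
\int_{\rm trip}\frac{dt}{N|X_a-X_b|}\le C\Big(\frac{\log N}{N^2\nu^5}+\rho+\frac{N\rho^2}d\Big)\le C\rho.
\end{equation}
The three terms come from the motion, the wait at $b$, and the other waits. By \eqref{motion} and \eqref{kick}, the terms omitted in \eqref{U} displace each $b$ by at most $C\rho$, and they displace $a$ by at most $CN\rho$.

\smallskip
\emph{Step 4. Stage $k$.} The stage has three parts.

(a) Number the free roots by height. If the $i$-th has height in $[(l-1)h,lh)$, assign to it the \emph{layer} $l$ and the height $lh+id$. Move all of them there simultaneously in time $\nu^{-9}$, with $w_a\le C\nu^5$ proportional to the required displacement. The assignment preserves the order, so the heights stay $d/30$ apart. We call these roots \emph{unused}.

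(b) Suppose that some layer $l$ contains five unused roots whose radii $R_b$ differ by at most $\lambda$. Send them, by five trips, to the heights
\[
(l+\tfrac12)h-iN^{-1/2}+m\lambda,\qquad m=4,3,2,1,0.
\]
Groups are formed in rounds of at most $\nu^{90}$, and $i$ is the number of the group in its round. Thus $iN^{-1/2}\ll h$. The five trips take time $C\nu^{-9}/N$, in which the radii change by $O(\nu^{-4}/N)\ll\lambda$. At scale $\lambda$ the shape of the group therefore lies well inside $Y_0$.

We unite the group into a root $a$ of level $k-1$, with $\ve_a=\lambda$. To keep the controls continuous, we first interpolate linearly, over a time $N^{-10}$, between the old and the new formulas for the energies of the old roots. The new formulas are \eqref{law} and \eqref{defV} for the new family of roots, followed by \eqref{rule} for $a$. Both sets of formulas give total energy $E$. By \eqref{static}, both give $E_b/\gamma_b\asymp\nu^6$ for the five roots, which thus move by less than $N^{-9}$. For every other root the interpolation is just \eqref{law} with an interpolated $V$. At its end $a$ is regular by \eqref{static}, and $\Phi(y^a)\le\Phi_0$.

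Later groups of the same round and layer are placed lower. So every other root, travellers included, stays at vertical distance at least $N^{-1/2}/2$ from $a$ during the round. The round ends, at a time $t'$, when $\lfloor\nu^{90}\rfloor$ groups have been formed or no further group exists. We then shrink all its roots to their natural scale by setting
\[
\ve_a(t)=\max\big\{\lambda\big(1-\nu^{120}(t-t')\big),\,e^{-\theta L_a}\big\},\qquad t'\le t\le t'+\nu^{-120}.
\]
Next we send each of them, by a trip, to the height $(l+\frac34)h+i'd$, where $i'\le N$ is the number of the group in the whole stage. Then a new round begins.

(c) When no group is left, each of the $O(1/h)$ layers contains $O(1/\lambda)$ unused roots. In all there are at most $CN\nu^{-4}$. Send the $i$-th of them, by a trip, to the height $\zeta_*-1/k+i\nu^2/N$. These roots are parked from time $t_{k-1}$ on.

We check the timing. Part (b) involves at most $2N$ trips of length at most $h$, and at most $C\nu^{110}$ rounds. Part (c) involves $CN\nu^{-4}$ trips of bounded length. The whole procedure thus takes time at most $C\nu^{-9}$, which is less than $t_{k-1}-t_k=c\nu^{-8}$. For the remaining time all $w_a$ vanish.

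We check the positions. By \eqref{motion} and \eqref{kick}, a free root that is not travelling leaves its assigned height by at most
\[
C\big(\nu^{-8}/N+N\rho+\lambda\nu^6\nu^{-119}\big)\ll d.
\]
The last term accounts for the time, at most $C\nu^{-119}$, that a root spends away from its natural scale. This justifies the separations used in Steps 2 and 3. In one stage the radii of the free roots change by at most $\nu^{-3}$, and their greatest height, outside part (c), increases by at most $3h$. The sums of these bounds over $k>k_0$ are small. Since $d_k/2\ge d_{k-1}/20$, the state of Step 2 is recovered at time $t_{k-1}$, and the roots remain well inside $S$.

\smallskip
\emph{Step 5. Later times.} Let $\tau=t-t_{k_0}\ge0$, and now write $N=N_{k_0}$, $\nu=\nu_{k_0}$. We again have $E\asymp\nu^6$. For all roots, set $w_a=\nu^5\zeta_a(t_{k_0})$. At $\tau=0$ the heights of two roots differ by at least $c\nu^{-4}(\gamma_a+\gamma_{a'})$. The errors in \eqref{motion} change this difference by $O((\gamma_a+\gamma_{a'})\tau)$. So all height differences are multiplied by factors comparable to $1+\nu^5\tau$, and \eqref{U} persists. By Lemma \ref{kernel} with $p=1+10^{-3}$,
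\[
\|u_a\|\le\frac C{(1+\nu^5\tau)^p}\Big(N^{p-1}\nu^{4p}+\sum_{j>k_0}\big(N_j^{p-1}\nu_j^{-2p}+\nu_j^{-4}j^{2p}\big)\Big)\le\frac{C\nu^{9/2}}{(1+\nu^5\tau)^p}.
\]
Because $\cH_{r^2}=0$, we have $|\dot P_a|\le C\gamma_a\|u_a\|$. Hence $P_a/(2\gamma_a)=R_a^2+O(\ve_a^2)$ changes by at most $C\nu^{-1/2}$ over $\tau\ge0$. The roots therefore stay in the interior of $S$ forever.

\smallskip
\emph{Step 6. The hypotheses of Corollary \ref{cont}.} Let $k$ be the current stage, or $k_0$ in Step 5. The last two terms in \eqref{defV} are bounded by $C\sum\gamma_a(U_a+w_a)+CE^{5/6}\le C\nu^5$. Hence $V\asymp E$. For a root of level $j\ge k-1$ we get $N_j\le L_a\le N_j^3$, and in particular $L_a\ge\Lambda A_j$.

Every root has $v_a\le N^2$, and a root of level $j$ is at distance at least $N_j^{-3}$ from the others. By Lemmas \ref{kernel} and \ref{cluster}, $M_a$ and the time derivatives of $R_a$, $P_a$ and $[\bar u_a]$ are at most $N_j^C$. So is $|\dot w_a|$.

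We claim that $|\dot V|\le N^C$, uniformly in $n$. The sum $\sum P_a$ is constant. The terms of \eqref{defV} are handled as above, except for those that involve two parked roots. For parked roots there is no truncation, and $2r^2K\cdot\ez=2r\partial_rG$. We symmetrize once more. Since $G$ is homogeneous of degree one, these terms add up to
\[
\sum_{a\ne a'}\iint\big(r\partial_rG+r'\partial_{r'}G-G\big)\,d\w_a\,d\w_{a'}=-\sum_{a\ne a'}\iint(z-z')\partial_zG\,d\w_a\,d\w_{a'},
\]
with sums over parked roots. The last kernel has derivatives of order $m=1,2$ bounded by $C|x-x'|^{-m}$. By \eqref{two} and \eqref{U}, the time derivative of the sum is $O(N^2)$. This proves the claim.

Thus $M_a+|\dot L_a|\le N_j^C\le\gamma_ae^{\theta N_j}$, which gives \eqref{H1}. The same polynomial bounds hold during the interpolations in Step 4(b), by \eqref{rule} and \eqref{two}.

It remains to check \eqref{H2} for a root of level $k-1$ which is not at its natural scale. Here $A_{k-1}/\Lambda=3^k\in[\nu^{136},\nu^{137}]$ and $\ve_a\le\lambda=\nu^{-192}$. The other free roots are at vertical distance at least $N^{-1/2}/2$, and all but one are $d/2$ apart. So $M_a\le CN^{1/2}/(Nd)\le C\nu^{104}$, and
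\[
L_a\ve_a+\gamma_a^{-1}\big(M_a\ve_a+|\dot\ve_a|\big)\le C\big(\nu^{14}+\nu^{112}+\nu^{128}\big)\le3^k.
\]
This is \eqref{H2}. By Corollary \ref{cont} the trees remain regular, and the solution of \eqref{ode} exists for all $t\ge t_n$.

\smallskip
\emph{Step 7. Passage to the limit.} The supports are uniformly bounded for bounded $t$, because $V\le CE$ is locally integrable. To verify (N), fix $t>0$, let $k$ be as in Step 6, and let $k<j<n$. Partition the rings into the trees of level $j$ and one more cluster, made of all the parked roots of level greater than $j$. By the separation of the roots, the bound on $L_a$ and Proposition \ref{tree}(i), the distances between these clusters are bounded below independently of $n$.

A parked root has $E_a\le C(t)\gamma_a$ and $U_a\le C$. Using Proposition \ref{tree}(i) again, we see that the energies of the clusters add up to at most
\[
C(t)\Big(\big(\tfrac9{10}\big)^{j-k-1}+\sum_{k<l\le j}\big(\tfrac9{10}\big)^{j-l}\nu_l^{-4}+\sum_{l>j}\nu_l^{-4}\Big).
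\]
This tends to zero as $j\to\infty$, so (N) holds. Propositions \ref{limit} and \ref{vel} complete the proof.
\end{proof}

We close with some questions that these arguments leave open. The growth of the energy as $t\to0$ in Theorem \ref{thm2} is needed to hold the roots at distinct heights against the induced velocity. For a filament some growth is unavoidable, by Proposition \ref{lower}. For data of finite energy we do not know whether there is always a solution with both nonnegative vorticity and bounded energy. For the filament, the least constant in front of $\log(1/t)$ lies between $3/4$ and $1$, and we have not determined it. Our solutions are not unique, and we make no claim that they are vanishing viscosity limits. Finally, it would be natural to allow data that reach the axis, and to carry the construction over to the helical flows of \cite{BLN}.

\end{document}
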